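\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Davis inequality for multi-parameter martingales]{The Davis inequality for multi-parameter martingales and applications to Hardy spaces and BMO}
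\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal function and the square function of a martingale with any number of indices have comparable $L^1$ norms, assuming only that the underlying filtrations commute. For two indices this settles the conjectured Davis inequality for (F4) filtrations, of which one half was known. The estimate holds with Muckenhoupt weights that have no large downward jumps, and by extrapolation we obtain the Burkholder--Davis--Gundy inequalities for all moderate convex functions. The proof freezes variables one at a time, and the extrapolation step adapts a lemma that Li, Martell and Ombrosi devised for multilinear weights: each new weight is measured relative to the previous one. As applications we show that martingale transforms are bounded on the maximal Hardy space, that martingales in this space converge almost surely, and that BMO functions are balayages of bounded densities.
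\end{abstract}

\maketitle

\section{Introduction}

The Davis inequality \cite{Dav} states that the maximal function $f^*$ and the square function $Sf$ of a martingale satisfy $\E f^*\approx\E Sf$. Its strength is that nothing is asked of the filtration. It identifies the two natural definitions of the Hardy space $H^1$, and it leads to the Burkholder--Davis--Gundy inequalities $\E\Phi(f^*)\approx\E\Phi(Sf)$ for convex $\Phi$ of moderate growth \cite{BDG,Gar}. Weighted forms can be found in \cite{Ose,ZK}. Below the exponent $1$ the comparison fails unless the jumps are restricted \cite{BG}.

For martingales with two indices, the standard hypothesis is the commutation condition (F4) of Cairoli and Walsh \cite{CW}. Under it, $\|f^*\|_p\approx\|Sf\|_p$ for $1<p<\infty$ by the inequalities of Cairoli \cite{Cai} and M\'etraux \cite{Met}, which are proved by iteration. The case $p=1$ is of a different nature. Brossard \cite{Bro} obtained it in 1980 for regular filtrations (see also \cite{Ber}), and it is known for strong martingales \cite{FI}. The monograph \cite{Wei} gives an account of this theory. For general (F4) filtrations Rzeszut \cite{Rze} recently proved that $\E f^*\lesssim\E Sf$, and stated the two-sided estimate as a conjecture. As far as we know, the inequality
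\begin{equation}\label{eq:problem}
\E Sf\lesssim\E f^*
\end{equation}
has remained open, even for the product of two filtrations.

Our goal is to prove \eqref{eq:problem} for any number of indices. A simple example shows why iteration is not enough. The Davis inequality for Hilbert-valued martingales gives $\E Sf\approx\E\sup_jS(f_{j,\cdot})$, so one would like to have a one-parameter inequality with values in $\ell^\infty$. There is none. Given a leaf $i$ of the dyadic tree of depth $n$, let $f_i$ be the martingale with increments $\pm1$ that alternates between $0$ and $1$ along the path to $i$ and is stopped when it leaves this path. Then $\max_if_i^*\le2$, while $\max_iSf_i=\sqrt n$ everywhere. Davis' own device, the removal of large jumps, does not carry over directly either. The event that a jump in the first index is large depends on the whole future of the second index, and multiplying by its indicator destroys the martingale property in that index.

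\medskip

We need some notation. Let $(\Omega,\F,\PP)$ be a probability space and let $[N]=\{1,\dots,N\}$. For each $\nu\in[N]$ let $(\F^\nu_j)_{j\ge0}$ be a complete filtration, with conditional expectations $E^\nu_j$. We assume throughout that the filtrations \emph{commute}:
\[
E^\nu_jE^\mu_l=E^\mu_lE^\nu_j\qquad(\nu\ne\mu).
\]
For $N=2$ this is (F4). If $k\in\mathbb N_0^N$, then $E_k:=\prod_\nu E^\nu_{k_\nu}$ is the conditional expectation on $\F_k:=\bigcap_\nu\F^\nu_{k_\nu}$. We put
\[
E^\nu_{-1}=0,\qquad \Delta^\nu_j=E^\nu_j-E^\nu_{j-1},\qquad \Delta_k=\prod_\nu\Delta^\nu_{k_\nu}.
\]
A \emph{martingale} is a family $f=(f_k)_{k\in\mathbb N_0^N}$ of integrable functions, with values in a separable Hilbert space, such that $f_k=E_kf_m$ whenever $k\le m$ coordinatewise. Its differences, maximal function and square function are
\[
d_kf=\Delta_kf_k,\qquad f^*=\sup_k|f_k|,\qquad Sf=\Big(\sum_k|d_kf|^2\Big)^{1/2}.
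\]

Given $1<p<\infty$ and a positive integrable function $w$, we write $w\in\W_p$ if there is $K$ such that, for all $\nu$ and $j$,
\begin{align}
(E^\nu_jw)\,(E^\nu_jw^{1-p'})^{p-1}&\le K,\label{eq:Ap}\\
E^\nu_{j-1}w&\le K\,E^\nu_jw.\label{eq:J}
\end{align}
The least such $K$ is denoted by $[w]_p$. Condition \eqref{eq:Ap} is the $A_p$ condition in each parameter, and \eqref{eq:J} rules out large downward jumps. We write $\E_wF=\E(Fw)$ and $w(A)=\E_w\one_A$. The conditional expectations and the Doob maximal operators of the measure $w\,d\PP$ are
\[
E^{\nu,w}_ju=\frac{E^\nu_j(uw)}{E^\nu_jw},\qquad M^\nu_wu=\sup_jE^{\nu,w}_j|u|.
\]
Finally, a convex function $\Phi:[0,\infty)\to[0,\infty)$ is \emph{moderate} if it vanishes exactly at $0$ and $\Phi(2t)\le c_\Phi\Phi(t)$ for all $t$.

\begin{Theorem}\label{thm:main}
Let $N\ge1$, $1<p<\infty$ and $w\in\W_p$. There is $C=C(N,p,[w]_p)$ such that every martingale $f$ satisfies
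\begin{equation}\label{eq:main}
C^{-1}\,\E_wf^*\le\E_wSf\le C\,\E_wf^*.
\end{equation}
Moreover, if $X$ is a Banach function space over $(\Omega,w\,d\PP)$ and each $M^\nu_w$ is bounded on the associate space $X'$, then
\begin{equation}\label{eq:mainX}
\|Sf\|_X\approx\|f^*\|_X,
\end{equation}
and if $\Phi$ is a moderate convex function, then
\begin{equation}\label{eq:mainPhi}
\E_w\Phi(Sf)\approx\E_w\Phi(f^*).
\end{equation}
The constants in \eqref{eq:mainX} depend in addition on the norms of the $M^\nu_w$, and those in \eqref{eq:mainPhi} on $c_\Phi$.
\end{Theorem}

The choice $w=1$ gives the answer to the problem above.

\begin{Corollary}\label{cor:main}
For any $N$ commuting filtrations and any martingale $f$,
\[
C_N^{-1}\,\E f^*\le\E Sf\le C_N\,\E f^*.
\]
Moreover, $\E\Phi(Sf)\approx\E\Phi(f^*)$ for every moderate convex $\Phi$, with constants that depend only on $N$ and $c_\Phi$.
\end{Corollary}

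\begin{Remark}
For $N=2$ and $w=1$, the left inequality in \eqref{eq:main} is the theorem of \cite{Rze}. We include a proof of this half in general, since it is a by-product of a decomposition that we need anyway. Our main contribution is the right inequality.
\end{Remark}

\begin{Remark}
For every filtration, $\W_p$ contains the $A_1$ weights (take $w=1$ in Lemma \ref{lem:chain}). If the filtrations are regular, meaning that $E^\nu_jh\le R\,E^\nu_{j-1}h$ for $h\ge0$ and $j\ge1$, then \eqref{eq:J} follows from \eqref{eq:Ap}.

In general \eqref{eq:J} cannot be dropped, even for $N=1$. Let $0<\eps<1/n$, let $\tau\ge1$ be geometric with parameter $\eps$, and let $\F_j$ be generated by $\min(\tau,j+1)$. Put $w=1$ on $\{\tau>n\}$ and $w=(n\eps)^{p-1}$ elsewhere. Then \eqref{eq:Ap} holds with $K=2^{p-1}$. Given signs $\sigma_j$, let $f$ have differences $\sigma_j(\one_{\{\tau>j\}}-\frac{1-\eps}{\eps}\one_{\{\tau=j\}})$ for $1\le j\le n$, and no others. As $\eps\to0$ we have $\E_wSf\to\sqrt n$. On the other hand, $\E_wf^*$ tends to $n$ for constant signs and to $1$ for alternating signs.
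\end{Remark}

We close the introduction with the idea of the proof. Its last step adapts an idea from the extrapolation theorem of Li, Martell and Ombrosi \cite{LMO} (see \cite{LMMOV,Nie,Cao} for later developments). They face a joint condition on several weights which is not a product of separate conditions. They freeze all components but one and absorb the frozen ones into the underlying measure. The joint condition then becomes an ordinary one relative to that measure, and a one-variable theorem, uniform in the measure, can be iterated.

Our proof resembles this scheme in two places. First, we freeze one index of the martingale and absorb it into an auxiliary counting measure, so that a martingale with $N$ indices becomes a family of martingales with $N-1$ indices. We therefore need a statement that is uniform over families. In place of the false $\ell^\infty$-valued inequality we prove
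\begin{equation}\label{eq:loaded-intro}
\E_w\max_iSf_i\lesssim\Big(\E_w\max_if_i^*\Big)^{\theta}\Big(\E_w\Big(\sum_i(Sf_i)^2\Big)^{1/2}\Big)^{1-\theta}
\end{equation}
for some $\theta>0$. For a single martingale this is the desired estimate. For $N-1$ indices, it says that the jumps of an $N$-parameter martingale are small compared with $Sf$ whenever $f^*$ is. Once the jumps are removed, we test against weights of the form $u_iw$, where the $u_i$ are linked by a bound on their sum, and an $L^2$ inequality finishes the inductive step. Second, to reach \eqref{eq:mainX} and \eqref{eq:mainPhi} we freeze $w$ and build a new weight that is $A_1$ relative to $w\,d\PP$ in each parameter. Lemma \ref{lem:chain}, a martingale analogue of \cite[Lemma 3.2(ii)]{LMO}, shows that the product is again in $\W_p$.

The other borrowed ingredients are the following. The $L^2$ inequality is a discrete form of Merryfield's lemma \cite{Mer}, and related computations appear in \cite{Bro}. Sorting differences by the conditional density of level sets goes back to \cite{Ber,CF}. Splitting into a predictable part and summable jumps is due to Davis and Garsia \cite{Dav,Gar}, and to Rzeszut \cite{Rze} for two indices. The iteration algorithm is Rubio de Francia's \cite{RdF}; it is run relative to a weight also in \cite{CMP,CGMP}.

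The paper is organized as follows. Section \ref{sec:app} contains the applications. Section \ref{sec:aux} collects the auxiliary results, the principal one being the decomposition in Lemma \ref{lem:dec}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the description of BMO in Section \ref{sec:bmo}.

\section{Applications}\label{sec:app}

In this section $w\in\W_p$, and $\Phi$ is a moderate convex function.

\subsection{Martingale transforms and almost sure convergence}

The square function is monotone in the sizes of the differences. By Theorem \ref{thm:main}, so is the maximal function, in the mean.

\begin{Corollary}
If $f$ and $g$ are martingales and $|d_kg|\le|d_kf|$ for all $k$, then $\E_w\Phi(g^*)\lesssim\E_w\Phi(f^*)$.
\end{Corollary}

\begin{Corollary}
If $\E f^*<\infty$, then $\sum_kd_kf$ converges unconditionally in the norm $g\mapsto\E g^*$, and $f_k$ converges almost surely as $\min_\nu k_\nu\to\infty$.
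\end{Corollary}

\begin{proof}
For a finite set $I$ of indices, let $f^I$ be the martingale with differences $\one_{\{k\notin I\}}d_kf$. Corollary \ref{cor:main} gives $Sf\in L^1$, and then $\E(f^I)^*\lesssim\E Sf^I\to0$ as $I$ increases. If $I=\{0,\dots,n\}^N$ and $\bn=(n,\dots,n)$, then $f^I_k=f_k-f_{\bn}$ for $k\ge\bn$. Hence the decreasing sequence $\sup_{k,m\ge\bn}|f_k-f_m|$ tends to $0$ in $L^1$, and so almost surely.
\end{proof}

\subsection{Vector-valued inequalities}

\begin{Corollary}
Let $1\le r<\infty$. Every sequence of martingales $f_i$ satisfies
\[
\E_w\Phi\Big(\sum_i(Sf_i)^r\Big)\approx\E_w\Phi\Big(\sum_i(f_i^*)^r\Big).
\]
In particular, $(Sf_i)_i$ and $(f_i^*)_i$ have comparable norms in $L^q(w;\ell^r)$ for $1\le r\le q<\infty$.
\end{Corollary}

\begin{proof}
Apply \eqref{eq:mainPhi} with the function $t^r$ and an arbitrary weight in $\W_p$, sum in $i$, and use Proposition \ref{prop:extra}.
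\end{proof}

\subsection{Continuous time}

Consider commuting filtrations indexed by $[0,\infty)$ and a martingale $(f_t)_{t\in[0,\infty)^N}$ with right-continuous paths. If $\pi$ is a finite product grid containing the origin, let $S_\pi f$ be the square function of the restriction of $f$ to $\pi$. The constants in Corollary \ref{cor:main} do not depend on the filtrations, so monotone convergence gives the following.

\begin{Corollary}
We have $\sup_\pi\E\Phi(S_\pi f)\approx\E\Phi(\sup_t|f_t|)$.
\end{Corollary}

\subsection{BMO and balayages}

For $B\subset[N]$ we write $k_B=(k_\nu)_{\nu\in B}$, and $e_B\in\{0,1\}^N$ is the indicator vector of $B$. Fix $n$, let $\bn=(n,\dots,n)$, and let $\phi\in L^\infty(\F_{\bn})$ be real-valued. Define $\|\phi\|_{\rm BMO}$ as the least $A\ge0$ such that
\[
\sum_{k_C\in\{1,\dots,n\}^C}\E\big(\one_{\Gamma_{k_C}}|\Delta_k\phi|^2\big)\le A^2\,\PP\Big(\bigcup_{k_C}\Gamma_{k_C}\Big)
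\]
whenever $C\subset[N]$, $B=[N]\setminus C$, $k_B\in\{0,\dots,n\}^B$ and $\Gamma_{k_C}\in\F_{k-e_C}$. For $N=1$ these conditions bound the jumps and the conditional quadratic oscillation. In that case the next result is the classical representation of BMO martingales \cite{Gar}.

\begin{Theorem}\label{thm:bmo}
With constants that depend only on $N$,
\[
\|\phi\|_{\rm BMO}\approx\sup\Big\{\E(f\phi):\ \E\max_{k\le\bn}|E_kf|\le1\Big\}
=\min\Big\{\Big\|\sum_{k\le\bn}|\mu_k|\Big\|_\infty:\ \phi=\sum_{k\le\bn}E_k\mu_k\Big\}.
\]
\end{Theorem}

The proof is in Section \ref{sec:bmo}.

\section{Auxiliary results}\label{sec:aux}

We fix $n$, and all indices $j$ and $k_\nu$ now range over $\{0,\dots,n\}$. For $B\subset[N]$ put
\[
E^B_k=\prod_{\nu\in B}E^\nu_{k_\nu},\quad \Delta^B_k=\prod_{\nu\in B}\Delta^\nu_{k_\nu},\quad
M^Bf=\max_{k_B}|E^B_kf|,\quad S^Bf=\Big(\sum_{k_B}|\Delta^B_kf|^2\Big)^{1/2}.
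\]
These operators act on functions, and $E^B_k$, $\Delta^B_k$ depend only on $k_B$. Thus $M^\emptyset f=S^\emptyset f=|f|$. We abbreviate $M=M^{[N]}$, $S=S^{[N]}$ and $\hat\nu=[N]\setminus\{\nu\}$.

The constant $[w]_p$ does not increase with $p$, so we may assume that $p\ge2$. We set
\[
s=2p\ge4.
\]
Implicit constants depend only on $N$, the exponents, and an upper bound $K$ for $[w]_p$. They never depend on $n$, on the filtrations, or on the size of a family.

We rely on three known facts about a single arbitrary filtration. Let $1<q<\infty$ and let $v$ satisfy the $A_q$ condition with constant $K$. Then, with bounds that depend only on $q$ and $K$:
\begin{itemize}
\item Doob's maximal operator is bounded on $L^q(v)$ \cite{Jaw,TT}.
\item The transforms $\sum_j\pm\Delta_j$ are bounded on $L^q(v)$. For $q=2$ see \cite{TTV,Lac,DP}. The other exponents follow by Rubio de Francia's extrapolation, which uses only the preceding item.
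\item The map $(f_t)_t\mapsto(E_{j(t)}f_t)_t$ is bounded on $L^q(v;\ell^2)$, for any indices $j(t)$. For $q=2$ this follows from H\"older's inequality, and again one extrapolates.
\end{itemize}
For $v=1$ these are the inequalities of Doob, Burkholder and Stein.

\begin{Lemma}\label{lem:Lq}
Let $1<q<\infty$, let $v$ satisfy the $A_q$ condition in each parameter, and let $C\subset[N]$. For Hilbert-valued functions,
\begin{enumerate}
\item[(i)] $\|M^Cf\|_{L^q(v)}\lesssim\|f\|_{L^q(v)}$;
\item[(ii)] $\|S^Cf\|_{L^q(v)}\approx\|E^C_{\bn}f\|_{L^q(v)}\lesssim\|f\|_{L^q(v)}$;
\item[(iii)] $\|(\sum_t|E^C_{k(t)}f_t|^2)^{1/2}\|_{L^q(v)}\lesssim\|(\sum_t|f_t|^2)^{1/2}\|_{L^q(v)}$, and the same holds with $\Delta^C_{k(t)}$ in place of $E^C_{k(t)}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Parts (i) and (iii) follow by iteration, since $\Delta^C_k$ is a signed sum of $2^{|C|}$ conditional expectations. For (ii), the operator $\prod_{\nu\in C}\sum_j\epsilon^\nu_j\Delta^\nu_j$ is bounded on Hilbert-valued $L^q(v)$ by the Marcinkiewicz--Zygmund theorem, and its square is $E^C_{\bn}$. Average over the signs $\epsilon^\nu_j$ and use the Khintchine--Kahane inequality.
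\end{proof}

The lemma applies to $v=w\in\W_p$ with any $q\ge p$, and to $v=w^{1-p'}$ with any $q\ge p'$. We record one consequence. Let $A$ be an event, and suppose that $T_k\subset\{E_k\one_A\ge\frac13\}$ for $k$ in some index set. If $a_k$ is $\F_k$-measurable, then $\one_{T_k}|a_k|\le3E_k(\one_A|a_k|)$. Therefore, for $q\ge p$,
\begin{equation}\label{eq:restrict}
\Big\|\Big(\sum_k\one_{T_k}|a_k|^2\Big)^{1/2}\Big\|_{L^q(w)}\lesssim\Big\|\one_A\Big(\sum_k|a_k|^2\Big)^{1/2}\Big\|_{L^q(w)}.
\end{equation}

\begin{Lemma}\label{lem:w}
Let $w\in\W_p$.
\begin{enumerate}
\item[(i)] If $R\ge0$ is $\F^\nu_{k_\nu}$-measurable for every $\nu\in B$, and $B'\subset B$, then $\E_wE^B_{k-e_{B'}}R\le K^N\E_wR$.
\item[(ii)] For any event $A$, we have $E_kw\lesssim\big(E_k(\one_A\sqrt w)\big)^2$ on $\{E_k\one_A\ge\frac13\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $R\ge0$ is $\F^\nu_j$-measurable, then \eqref{eq:J} gives
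\[
\E_wE^\nu_{j-1}R=\E(R\,E^\nu_{j-1}w)\le K\,\E(R\,E^\nu_jw)=K\,\E_wR.
\]
By commutation, $E^\nu_{j-1}$ preserves measurability in the other parameters, and (i) follows.

By \eqref{eq:Ap}, each $E^\nu_j$ has norm at most $K^{1/p}$ on $L^p(w)$. Localizing the resulting bound for $E_k$ to events of $\F_k$, we get $(E_kh)^pE_kw\le K^NE_k(h^pw)$ for $h\ge0$. Let $h$ be the indicator of $\{w<\gamma E_kw\}$, where $\gamma=6^{1-p}K^{-N}$. Then $E_kh\le\frac16$. Hence $E_k(\one_A\sqrt w)\ge\frac16(\gamma E_kw)^{1/2}$ on $\{E_k\one_A\ge\frac13\}$.
\end{proof}

The next lemma allows us to freeze $w$ and work relative to $w\,d\PP$. The operators $E^{\nu,w}_j$ need not commute, so its hypothesis is stated one parameter at a time.

\begin{Lemma}\label{lem:chain}
Let $w\in\W_p$, and let $u>0$ satisfy $\E_wu<\infty$ and $M^\nu_wu\le\beta u$ for every $\nu$. Then $uw\in\W_p$ and $[uw]_p\le\beta[w]_p$.
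\end{Lemma}

\begin{proof}
Fix $\nu$ and put $u_j=E^{\nu,w}_ju$, so that $E^\nu_j(uw)=u_jE^\nu_jw$. Since $u\ge u_j/\beta$,
\[
\big(E^\nu_j(uw)^{1-p'}\big)^{p-1}\le\beta u_j^{-1}\big(E^\nu_jw^{1-p'}\big)^{p-1}.
\]
This gives \eqref{eq:Ap} for $uw$. Applying $E^{\nu,w}_j$ to $u_{j-1}\le\beta u$ we find $u_{j-1}\le\beta u_j$, which gives \eqref{eq:J}.
\end{proof}

We now prove the version of Merryfield's lemma that we need. It holds for all filtrations.

\begin{Lemma}\label{lem:mer}
Let $h$ be bounded and Hilbert-valued, and let $g\in L^2$ be real-valued. Then
\[
\sum_k\E\,|\Delta_kh|^2(E_kg)^2\le20^N\sum_{B'\subset B\subset[N]}\ \sum_{\substack{k:\ k_\nu=n\\ \text{for all }\nu\notin B}}\E\,|E_{k-e_{B'}}h|^2\,|\Delta^B_kE_{\bn}g|^2.
\]
\end{Lemma}

\begin{proof}
Let $F$ be a bounded martingale and $G$ a real $L^2$ martingale, both with one index, and let $F_{-1}=G_{-1}=0$. Put $Q=\sum_{j\ge1}\E|d_jF|^2G_{j-1}^2$. By orthogonality and summation by parts,
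\[
Q=\sum_{j\ge1}\E\big(|F_j|^2-|F_{j-1}|^2\big)G_{j-1}^2\le\E|F_n|^2G_n^2-\sum_{j\ge1}\E|F_j|^2(G_j^2-G_{j-1}^2).
\]
We have $G_j^2-G_{j-1}^2\ge2G_{j-1}d_jG$ and $\E|F_{j-1}|^2G_{j-1}d_jG=0$. Hence
\begin{align*}
Q&\le\E|F_n|^2G_n^2+2\sum_{j\ge1}\E\,|d_jF|\,\big(|F_j|+|F_{j-1}|\big)\,|G_{j-1}|\,|d_jG|\\
&\le\E|F_n|^2G_n^2+\frac Q2+4\sum_{j\ge1}\E\big(|F_j|^2+|F_{j-1}|^2\big)|d_jG|^2.
\end{align*}
Absorb $Q/2$, use $G_j^2\le2G_{j-1}^2+2|d_jG|^2$, and add the term $j=0$. This gives
\begin{equation}\label{eq:mer1}
\sum_{j\ge0}\E|d_jF|^2G_j^2\le20\Big(\E|F_n|^2G_n^2+\sum_{j\ge0}\E\big(|F_j|^2+|F_{j-1}|^2\big)|d_jG|^2\Big).
\end{equation}
Now apply \eqref{eq:mer1} successively in the parameters $1,\dots,N$, with the other indices fixed. At stage $\nu$, $F_j$ and $G_j$ arise from $E^\nu_jh$ and $E^\nu_jg$ by applying conditional expectations or differences in the other parameters. They are martingales in $j$ by commutation.
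\end{proof}

By a \emph{family} we mean a finite collection $\ff=(f_i)$ of bounded Hilbert-valued functions with $E_{\bn}f_i=f_i$. We attach to it four functions:
\begin{gather*}
\cM(\ff)=\max_iMf_i,\qquad \cS(\ff)=\max_iSf_i,\qquad \cU(\ff)=\Big(\sum_i(Sf_i)^2\Big)^{1/2},\\
\cJ(\ff)=\max_{\nu,i,j}S^{\hat\nu}(\Delta^\nu_jf_i).
\end{gather*}
The last one measures the largest jump, and $\cJ\le\cS\le\cU$. When the argument is omitted, it is $\ff$. For $l\in\mathbb Z$ and $\Psi\in\{\cU,\cJ\}$ set
\[
\Omega_l=\{\cU>2^l\},\qquad a_l(\Psi)=2^{l(1-s)}\,\E_w\big(\Psi\,\cU^{s-1}\one_{\Omega_{l+1}^c}\big).
\]
Summing geometric series, we get
\begin{equation}\label{eq:sums}
\sum_l2^lw(\Omega_l)\lesssim\E_w\cU,\qquad \sum_la_l(\Psi)\lesssim\E_w\Psi.
\end{equation}
Moreover, let $C\subset[N]$ and $B=[N]\setminus C$. The functions $S^C(\Delta^B_kf_i)$, indexed by $i$ and $k_B$, have $\ell^2$ norm $\cU$. If $B\neq\emptyset$, each of them is at most $\cJ$. Since $s\ge3$, it follows that
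\begin{equation}\label{eq:Psi}
\sum_{i,k_B}S^C(\Delta^B_kf_i)^s\le\Psi_B\,\cU^{s-1},\qquad\text{where }\Psi_\emptyset=\cU\text{ and }\Psi_B=\cJ\text{ for }B\ne\emptyset.
\end{equation}

The following lemma sorts each difference by a level $l$ and by the set $C$ of parameters in which this level can be predicted.

\begin{Lemma}\label{lem:dec}
There is $c=c(N)>0$ with the following property. Given a family $\ff$, there are events $D^{l,C}_k\in\F_k$, for $l\in\mathbb Z$ and $C\subset[N]$, which are pairwise disjoint for fixed $k$ and satisfy the following, with $B=[N]\setminus C$.
\begin{enumerate}
\item[(i)] On $D^{l,C}_k$ we have $E_k\one_{\Omega_{l+1}^c}\ge\frac12$ and $|\Delta_kf_i|\le2^{l+1}$. Outside $\bigcup_{l,C}D^{l,C}_k$ we have $\Delta_kf_i=0$.
\item[(ii)] $D^{l,C}_k$ is contained in $\Gamma^{l,C}_k:=\{E^C_{k-e_C}\Delta^B_k\one_{\Omega_l}>c\}$. This event is empty if $k_\nu=0$ for some $\nu\in C$, and belongs to $\F_{k-e_C}$ otherwise. The events $O^{l,C}_{k_B}:=\bigcup_{k_C}\Gamma^{l,C}_k$ satisfy $\sum_{k_B}w(O^{l,C}_{k_B})\lesssim w(\Omega_l)$.
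\item[(iii)] The functions $f_i^{l,C}:=\sum_k\Delta_k(\one_{D^{l,C}_k}\Delta_kf_i)$ satisfy $f_i=\sum_{l,C}f_i^{l,C}$, with uniform convergence, and
\[
\sum_l\E_w\big(\cM(\ff^{l,C})+\cS(\ff^{l,C})\big)\lesssim(\E_w\Psi_B)^{1/s}(\E_w\cU)^{1-1/s}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $\pi^l_k=E_k\one_{\Omega_l}$, which is zero if a coordinate of $k$ equals $-1$. It is nonincreasing in $l$ and vanishes for large $l$. On $\{|\Delta_kf_i|>2^l\}\in\F_k$ we have $\cU>2^l$, and so $\pi^l_k=1$. Thus the events $D^l_k=\{\pi^l_k>\frac12\ge\pi^{l+1}_k\}$ are disjoint in $l$, and any partition of them satisfies (i).

Let $c_m=2^{-1-(N+1)m}$ and $c=c_N/2$. At a point of $D^l_k$, consider the sets $C$ such that $\pi^l_{k-e_C}>c_{|C|}$. The empty set is one of them. Choose one of largest cardinality, breaking ties by a fixed order. This defines a partition of $D^l_k$ into events $D^{l,C}_k\in\F_k$. On $D^{l,C}_k$ we have $\pi^l_{k-e_{C\cup B'}}\le c_{|C|+1}$ for every nonempty $B'\subset B$. Therefore
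\[
E^C_{k-e_C}\Delta^B_k\one_{\Omega_l}=\sum_{B'\subset B}(-1)^{|B'|}\pi^l_{k-e_{C\cup B'}}>c_{|C|}-2^Nc_{|C|+1}=\frac{c_{|C|}}2\ge c.
\]
This proves the inclusion in (ii), and the same formula gives the assertions about $\Gamma^{l,C}_k$. Since $O^{l,C}_{k_B}\subset\{M^C(\Delta^B_k\one_{\Omega_l})>c\}$ and $s\ge2$, Lemma \ref{lem:Lq} yields
\[
\sum_{k_B}w(O^{l,C}_{k_B})\lesssim\sum_{k_B}\E_w|\Delta^B_k\one_{\Omega_l}|^s\le\E_w(S^B\one_{\Omega_l})^s\lesssim w(\Omega_l).
\]

The expansion in (iii) follows from (i), because $f_i=\sum_k\Delta_k\Delta_kf_i$. To prove the estimate, fix $l$ and $C$ and write
\[
f^{l,C}_i=\sum_{k_B}\Delta^B_kb_{i,k_B},\qquad b_{i,k_B}=\sum_{k_C}\Delta^C_k\big(\one_{D^{l,C}_k}\Delta_kf_i\big).
\]
Let $R_{k_B}=\max_i(M^Cb_{i,k_B}+S^Cb_{i,k_B})$. This function is $\F^\nu_{k_\nu}$-measurable for $\nu\in B$. The triangle inequality and the conditional Jensen inequality give
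\[
\cM(\ff^{l,C})+\cS(\ff^{l,C})\le2\sum_{k_B}\sum_{B'\subset B}E^B_{k-e_{B'}}R_{k_B}.
\]
By Lemma \ref{lem:w}(i), it is enough to estimate $\sum_{k_B}\E_wR_{k_B}$.

Multiplication by the indicator of $\Gamma^{l,C}_k$ commutes with $\Delta^C_k$, by (ii). Consequently
\begin{equation}\label{eq:support}
\Delta^C_k\big(\one_{D^{l,C}_k}\Delta_kf_i\big)=0\quad\text{outside }\Gamma^{l,C}_k,
\end{equation}
and $R_{k_B}$ vanishes outside $O^{l,C}_{k_B}$. Next, using Lemma \ref{lem:Lq}, then \eqref{eq:restrict} with $A=\Omega_{l+1}^c$, and then \eqref{eq:Psi}, we obtain
\[
\sum_{k_B}\E_wR_{k_B}^s\lesssim\sum_{i,k_B}\E_w(S^Cb_{i,k_B})^s\lesssim\sum_{i,k_B}\E_w\big(\one_{\Omega_{l+1}^c}S^C(\Delta^B_kf_i)^s\big)\le2^{l(s-1)}a_l(\Psi_B).
\]
H\"older's inequality and (ii) now give
\[
\sum_{k_B}\E_wR_{k_B}\lesssim a_l(\Psi_B)^{1/s}\big(2^lw(\Omega_l)\big)^{1-1/s}.
\]
Summing in $l$, with H\"older's inequality and \eqref{eq:sums}, completes the proof.
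\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

There are three steps. The first reduces \eqref{eq:loaded-intro} to a bound for the jumps, in which one index is frozen. The second iterates this reduction and proves \eqref{eq:main}. The third obtains \eqref{eq:mainX} and \eqref{eq:mainPhi} by extrapolation.

\subsection{Step 1: Freezing one parameter}

\begin{Proposition}\label{prop:one}
Let $N\ge1$ and $\kappa=\frac1{s(s+1)}$. Every family satisfies
\[
\E_w\cS\lesssim(\E_w\cM+\E_w\cJ)^{\kappa}\,(\E_w\cU)^{1-\kappa}.
\]
\end{Proposition}

\begin{proof}
We may assume that $\E_w\cU=1$. Let $\delta=\E_w\cM+\E_w\cJ$, which is then positive. Since $\cS\le\cU$, we may also assume that $\delta<1$. Put
\[
\eta=\delta^{1/s},\qquad \eps=\eta^{2/(s+1)}.
\]
Then $\eta\le\eps^{1/2}=\delta^\kappa$ and $\eps^{-s/2}\eta=\eps^{1/2}$. We have to show that $\E_w\cS\lesssim\eps^{1/2}$.

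\medskip\noindent\textbf{Removing the jumps.}
Apply Lemma \ref{lem:dec} and let $\ff'=\sum_l\ff^{l,[N]}$. The family $\ff-\ff'$ consists of the terms with $B\ne\emptyset$, so part (iii) gives $\E_w(\cM(\ff-\ff')+\cS(\ff-\ff'))\lesssim\eta$. Thus
\begin{equation}\label{eq:Mprime}
\E_w\cM(\ff')\lesssim\eta,
\end{equation}
and it suffices to prove that $\E_w\cS(\ff')\lesssim\eps^{1/2}$.

For $L\in\mathbb Z$ define
\[
A_L=\{M\one_{\Omega_{L+1}}>c\}\cup\{\cM(\ff')>\eta2^L\},\qquad \widetilde A_L=\{M\one_{A_L}>\tfrac13\},\qquad m_L=2^Lw(\widetilde A_{L-1}).
\]
These events decrease with $L$ and are empty for large $L$. Also $A_L\subset\widetilde A_L$, because $A_L\in\F_{\bn}$. By Lemma \ref{lem:Lq}(i), \eqref{eq:sums} and \eqref{eq:Mprime},
\begin{equation}\label{eq:mL}
\sum_Lm_L\lesssim1.
\end{equation}
Outside $\bigcup_L\widetilde A_L$ we have $\cM(\ff')=0$, and so $\cS(\ff')=0$. Hence
\begin{equation}\label{eq:layers}
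\E_w\cS(\ff')=\sum_LI_L,\qquad I_L:=\E_w\big(\cS(\ff')\one_{\widetilde A_{L-1}\setminus\widetilde A_L}\big).
\end{equation}

\medskip\noindent\textbf{Localization.}
Fix $L$ and write $\lambda=2^L$, $a=a_L(\cU)$, $b=a_L(\cJ)$ and $\hh=\sum_{l\le L}\ff^{l,[N]}$. For $l>L$, the event $\Gamma^{l,[N]}_k$ is contained in $\{M\one_{\Omega_{L+1}}>c\}$. By \eqref{eq:support}, all the differences of $\ff'-\hh$ therefore vanish outside $A_L$. In particular,
\begin{equation}\label{eq:agree}
\cS(\hh)=\cS(\ff')\quad\text{and}\quad\cM(\hh)=\cM(\ff')\le\eta\lambda\qquad\text{on }A_L^c.
\end{equation}
We have $\Delta_kh_i=\Delta_k(\one_{T_k}\Delta_kf_i)$, where $T_k=\bigcup_{l\le L}D^{l,[N]}_k$. By Lemma \ref{lem:dec}(i), $T_k$ is contained in $\{E_k\one_{\Omega^c_{L+1}}\ge\frac12\}$. Regarding the family as one Hilbert-valued function, we deduce from Lemma \ref{lem:Lq}(iii) and \eqref{eq:restrict} that
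\begin{equation}\label{eq:Uh}
\E_w\cU(\hh)^s\lesssim\E_w\big(\cU^s\one_{\Omega_{L+1}^c}\big)=\lambda^{s-1}a.
\end{equation}
Let $\Theta=\max_{\nu,i,j}M^{\hat\nu}(\Delta^\nu_jh_i)$. The same argument for fixed $\nu$, $i$ and $j$, combined with Lemma \ref{lem:Lq}(i), (ii) and with \eqref{eq:Psi}, gives
\begin{equation}\label{eq:Theta}
\E_w\Theta^s\lesssim\sum_{\nu,i,j}\E_wS^{\hat\nu}(\Delta^\nu_jh_i)^s\lesssim\sum_{\nu,i,j}\E_w\big(\one_{\Omega_{L+1}^c}S^{\hat\nu}(\Delta^\nu_jf_i)^s\big)\lesssim\lambda^{s-1}b.
\end{equation}

\medskip\noindent\textbf{The linked weights.}
Put
\[
Z_i=\{Sh_i>\eps\lambda\},\qquad u_i=\one_{Z_i\setminus A_L},\qquad \cN=\sum_iu_i,\qquad g_i=\sqrt{u_iw}.
\]
The function $\cN$ takes integer values and is at most $(\eps\lambda)^{-2}\cU(\hh)^2$. Since $1<p'\le p$ and $s=2p$, \eqref{eq:Uh} implies that
\begin{equation}\label{eq:N}
\E_w\cN\le\E_w\cN^{p'}\le\E_w\cN^p\lesssim\eps^{-s}\lambda^{-1}a.
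\end{equation}
Define
\[
X_i^2=\sum_k|\Delta_kh_i|^2\one_{\{E_ku_i\ge1/3\}},\qquad Y_i^2=\sum_k|\Delta_kh_i|^2\one_{\{E_k\one_{Z_i^c}\ge1/3\}}.
\]
We have $u_i+\one_{Z_i^c}+\one_{A_L}\ge1$ everywhere, and $E_k\one_{A_L}\le\frac13$ outside $\widetilde A_L$. So $Sh_i\le X_i+Y_i$ outside $\widetilde A_L$. By \eqref{eq:agree} and H\"older's inequality,
\begin{equation}\label{eq:IL}
I_L\le\Big(\sum_i\E_wX_i^2\Big)^{\frac12}\Big(\frac{m_L}\lambda\Big)^{\frac12}+\Big(\sum_i\E_wY_i^{2s}\Big)^{\frac1{2s}}\Big(\frac{m_L}\lambda\Big)^{1-\frac1{2s}}.
\end{equation}

For the second sum we use \eqref{eq:restrict} with $q=2s$ and $A=Z_i^c$, and then \eqref{eq:Uh}:
\begin{equation}\label{eq:Y}
\sum_i\E_wY_i^{2s}\lesssim\sum_i\E_w\big(\one_{Z_i^c}(Sh_i)^{2s}\big)\le(\eps\lambda)^s\,\E_w\cU(\hh)^s\lesssim\eps^s\lambda^{2s-1}a.
\end{equation}

We turn to the first sum. The $k$-th term of $X_i^2$ is $\F_k$-measurable, so in its expectation $w$ may be replaced by $E_kw$. Lemma \ref{lem:w}(ii) then gives
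\[
\E_wX_i^2\lesssim\sum_k\E\,|\Delta_kh_i|^2(E_kg_i)^2,
\]
and we apply Lemma \ref{lem:mer}. Let $B'\subset B$ and $k$ be as in that lemma. We claim that
\begin{equation}\label{eq:claim}
|E_{k-e_{B'}}h_i|\le\eta\lambda+N\Theta\qquad\text{on }\{\Delta^B_kE_{\bn}g_i\ne0\}.
\end{equation}
Consider the event $H=\{|E_{k-e_B}h_i|>\eta\lambda\}$. Either it is empty or it belongs to $\F_{k-e_B}$. By \eqref{eq:agree} it is contained in $A_L$, so $\one_Hg_i=0$. Since $k_\nu=n$ for $\nu\notin B$, we have $\Delta^B_kE_{\bn}=\sum_{B''\subset B}(-1)^{|B''|}E_{k-e_{B''}}$, and this operator commutes with multiplication by $\one_H$. Hence $\Delta^B_kE_{\bn}g_i=0$ on $H$. Finally, one passes from $E_{k-e_B}h_i$ to $E_{k-e_{B'}}h_i$ by raising at most $N$ coordinates by one, and each such step changes the value by at most $\Theta$. This proves \eqref{eq:claim}.

Writing $\Sigma_B^2=\sum_iS^B(E_{\bn}g_i)^2$, we have shown that
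\[
\sum_i\E_wX_i^2\lesssim\sum_B\big(\eta^2\lambda^2\,\E\Sigma_B^2+\E(\Theta^2\Sigma_B^2)\big).
\]
By orthogonality, $\E\Sigma_B^2\le\sum_i\E g_i^2=\E_w\cN$. For the other term we use H\"older's inequality, and then Lemma \ref{lem:Lq}(ii) in $L^{2p'}(w^{1-p'})$ for the Hilbert-valued function $(E_{\bn}g_i)_i$:
\[
\E(\Theta^2\Sigma_B^2)\le(\E_w\Theta^{s})^{\frac1p}\big(\E\,\Sigma_B^{2p'}w^{1-p'}\big)^{\frac1{p'}}
\lesssim(\E_w\Theta^{s})^{\frac1p}\big(\E\,(\cN w)^{p'}w^{1-p'}\big)^{\frac1{p'}}.
\]
The last expectation is $\E_w\cN^{p'}$. Insert \eqref{eq:Theta} and \eqref{eq:N}, and note that $\frac{s-1}p-\frac1{p'}=1$. We obtain
\begin{equation}\label{eq:X}
\sum_i\E_wX_i^2\lesssim\eps^{-s}\lambda\,\big(\eta^2a+b^{1/p}a^{1/p'}\big).
\end{equation}

\medskip\noindent\textbf{Summation.}
By \eqref{eq:IL}, \eqref{eq:Y} and \eqref{eq:X},
\[
I_L\lesssim\eps^{-s/2}\big(\eta^2a_L(\cU)+a_L(\cJ)^{1/p}a_L(\cU)^{1/p'}\big)^{1/2}m_L^{1/2}+\eps^{1/2}a_L(\cU)^{\frac1{2s}}m_L^{1-\frac1{2s}}.
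\]
From \eqref{eq:sums} we know that $\sum_La_L(\cU)\lesssim1$ and $\sum_La_L(\cJ)\lesssim\delta=\eta^{2p}$. Together with \eqref{eq:mL}, \eqref{eq:layers} and H\"older's inequality, this yields
\[
\E_w\cS(\ff')\lesssim\eps^{-s/2}\eta+\eps^{1/2}=2\eps^{1/2}.\qedhere
\]
\end{proof}

\subsection{Step 2: Iteration over all parameters}

We claim that for every $N\ge0$ and every family,
\begin{equation}\label{eq:loaded}
\E_w\cS\lesssim(\E_w\cM)^{\theta_N}(\E_w\cU)^{1-\theta_N},\qquad\theta_N=\kappa^N.
\end{equation}
For $N=0$ we have $\cS=\cM=\max_i|f_i|$, and there is nothing to prove.

Let $N\ge1$, assume \eqref{eq:loaded} for $N-1$ filtrations, and normalize $\E_w\cU(\ff)=1$. Since $\cS\le\cU$, we may assume that $\E_w\cM(\ff)\le1$. Fix $\nu$, and regard $\ff^\nu=(\Delta^\nu_jf_i)_{i,j}$ as a family relative to the $N-1$ filtrations indexed by $\hat\nu$. The weight $w$ satisfies \eqref{eq:Ap} and \eqref{eq:J} for these filtrations with the same $K$. Relative to them,
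\[
\cU(\ff^\nu)=\cU(\ff),\qquad\cM(\ff^\nu)\le2\cM(\ff),\qquad\max_\nu\cS(\ff^\nu)=\cJ(\ff).
\]
The induction hypothesis thus gives $\E_w\cJ(\ff)\lesssim(\E_w\cM(\ff))^{\theta_{N-1}}$. Now \eqref{eq:loaded} follows from Proposition \ref{prop:one}.

Consider a family with a single member $f$. Then $\cS=\cU=Sf$ is bounded, and \eqref{eq:loaded} becomes $\E_wSf\lesssim\E_wMf$. Conversely, Lemma \ref{lem:dec}(iii) and $\Psi_B\le\cU$ give $\E_wMf\lesssim\E_wSf$. We have proved that
\begin{equation}\label{eq:finite}
\E_wSf\approx\E_wMf
\end{equation}
for bounded $\F_{\bn}$-measurable $f$, uniformly in $n$.

Suppose now that $f$ is $\F_{\bn}$-measurable and merely integrable. If $\E_w|f|=\infty$, both sides of \eqref{eq:finite} are infinite. Otherwise the truncations $f\one_{\{|f|\le t\}}$ converge to $f$ in $L^1(w)$ as $t\to\infty$. By repeated use of Lemma \ref{lem:w}(i), each of the finitely many operators $E_k$ is bounded on the $\F_{\bn}$-measurable functions in $L^1(w)$. So \eqref{eq:finite} passes to the limit. Applying it to the term $f_{\bn}$ of a martingale and letting $n\to\infty$, we obtain \eqref{eq:main}.

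\subsection{Step 3: Extrapolation}

The remaining assertions follow by applying the next result to the pairs $(Sf,f^*)$ and $(f^*,Sf)$. Banach function spaces are understood in the sense of \cite{BS}.

\begin{Proposition}\label{prop:extra}
Let $F$ and $G$ be nonnegative measurable functions such that $\E_vF\le\Lambda([v]_p)\,\E_vG$ for all $v\in\W_p$, where $\Lambda$ is increasing. If $w$, $X$ and $\Phi$ are as in Theorem \ref{thm:main}, then
\[
\|F\|_X\lesssim\|G\|_X\qquad\text{and}\qquad\E_w\Phi(F)\lesssim\E_w\Phi(G).
\]
The constants depend only on $\Lambda$, $N$, $[w]_p$, and on the norms of the $M^\nu_w$ or on $c_\Phi$, respectively.
\end{Proposition}

\begin{proof}
We freeze $w$. Let $T=\sum_\nu M^\nu_w$ and $\beta=\sum_\nu\|M^\nu_w\|_{X'\to X'}$. Given $u>0$ with $\|u\|_{X'}\le1$, put
\[
\mathcal Ru=\sum_{m\ge0}(2\beta)^{-m}T^mu.
\]
Then $u\le\mathcal Ru$, $\|\mathcal Ru\|_{X'}\le2$, and $M^\nu_w\mathcal Ru\le2\beta\,\mathcal Ru$ for every $\nu$. Also $\E_w\mathcal Ru<\infty$, because the measure is finite. By Lemma \ref{lem:chain}, $v=w\,\mathcal Ru$ belongs to $\W_p$ and $[v]_p\le2\beta[w]_p$. Therefore
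\[
\E_w(Fu)\le\E_vF\le\Lambda(2\beta[w]_p)\,\E_w(G\,\mathcal Ru)\le2\Lambda(2\beta[w]_p)\,\|G\|_X.
\]
Taking the supremum over $u$ proves the first estimate.

For the second, let $t>0$ and let $X$ be the Orlicz space of $\Phi/t$ over $w\,d\PP$, with the Luxemburg norm. We use the convexity lemma of \cite[Theorem 3.2]{BDG}, which holds for any filtration and any finite measure. It says that, for $z_j\ge0$,
\[
\E_w\Phi\Big(\sum_jE^{\nu,w}_jz_j\Big)\le C(c_\Phi)\,\E_w\Phi\Big(\sum_jz_j\Big).
\]
Hence $\|\sum_jE^{\nu,w}_jz_j\|_X\lesssim\|\sum_jz_j\|_X$, uniformly in $t$. For $u,z\ge0$ and pairwise disjoint events $H_j$ we deduce that
\[
\E_w\Big(z\sum_j\one_{H_j}E^{\nu,w}_ju\Big)=\E_w\Big(u\sum_jE^{\nu,w}_j(z\one_{H_j})\Big)\lesssim\|u\|_{X'}\|z\|_X.
\]
So the operators $M^\nu_w$ are bounded on $X'$, and $\|F\|_X\le C\|G\|_X$ with $C$ independent of $t$. We may assume that $0<\E_w\Phi(G)<\infty$. Choosing $t=\E_w\Phi(G)$ gives $\E_w\Phi(F/C)\le\E_w\Phi(G)$, and the claim follows because $\Phi$ is moderate.
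\end{proof}

This completes the proof of Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:bmo}}\label{sec:bmo}

Denote by $\|\phi\|_*$ the supremum in the statement. It may be taken over bounded real $\F_{\bn}$-measurable $f$. The map $f\mapsto(E_kf)_{k\le\bn}$ is an isometry from $L^1(\F_{\bn})$, normed by $\E Mf$, into $L^1(\Omega;\ell^\infty)$. Here $\ell^\infty$ is finite-dimensional, so the dual of the target is $L^\infty(\Omega;\ell^1)$. The equality in the theorem is therefore a consequence of the Hahn--Banach theorem.

To bound $\|\phi\|_*$, apply Lemma \ref{lem:dec} with $w=1$ to the single function $f$, so that $\cU=Sf$. By parts (i) and (ii), the Cauchy--Schwarz inequality, and \eqref{eq:restrict} with $q=2$,
\begin{align*}
\E(f\phi)&=\sum_{l,C}\sum_{k_B}\sum_{k_C}\E\big(\one_{D^{l,C}_k}\,\Delta_kf\,\Delta_k\phi\big)\\
&\lesssim\|\phi\|_{\rm BMO}\sum_{l,C}\sum_{k_B}\Big(\E\,\one_{\Omega_{l+1}^c}S^C(\Delta^B_kf)^2\Big)^{1/2}\,\PP(O^{l,C}_{k_B})^{1/2}\\
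&\lesssim\|\phi\|_{\rm BMO}\sum_l\Big(2^{-l}\,\E\,\one_{\Omega_{l+1}^c}(Sf)^2\Big)^{1/2}\big(2^l\PP(\Omega_l)\big)^{1/2}
\lesssim\|\phi\|_{\rm BMO}\,\E Sf.
\end{align*}
Corollary \ref{cor:main} now gives $\|\phi\|_*\lesssim\|\phi\|_{\rm BMO}$.

Conversely, take $C$, $B$, $k_B$ and $\Gamma_{k_C}$ as in the definition of the BMO norm, and let $\Gamma=\bigcup_{k_C}\Gamma_{k_C}$. Put
\[
b=\sum_{k_C}\one_{\Gamma_{k_C}}\Delta_k\phi,\qquad f=\Delta^B_kb,\qquad t=\sum_{k_C}\E\big(\one_{\Gamma_{k_C}}|\Delta_k\phi|^2\big).
\]
The events $\Gamma_{k_C}$ are predictable in the parameters of $C$, so $\Delta^C_kb=\one_{\Gamma_{k_C}}\Delta_k\phi$. It follows that $\E(f\phi)=\|b\|_2^2=t$, and that $M^Cb$ vanishes outside $\Gamma$. By Lemma \ref{lem:Lq}(i),
\[
t\le\|\phi\|_*\,\E Mf\le2^N\|\phi\|_*\,\E M^Cb\lesssim\|\phi\|_*\,t^{1/2}\,\PP(\Gamma)^{1/2}.
\]
Hence $\|\phi\|_{\rm BMO}\lesssim\|\phi\|_*$. \qed

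\end{document}
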